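\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Undecidability of rings of abelian integers]{An elementary proof that every ring of abelian integers is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
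We give a short proof of the theorem of Mazur, Rubin and Shlapentokh that $\oo_K$ has undecidable first-order theory whenever $K/\Q$ is abelian. We write down one formula without parameters that defines $\Z$ in every ring of algebraic integers contained in $\Qtr(i)$, where $\Qtr$ is the field of totally real numbers. In particular, every ring of totally real integers is undecidable. The main arithmetic input is that a nonzero algebraic integer has a conjugate of absolute value at least $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{The main results}

We give an elementary proof of the following theorem of B. Mazur, K. Rubin and A. Shlapentokh \cite[Theorem 1.1]{MRS26}.\footnote{Shortly before, C. Springer \cite{Sp26} had treated a class of fields that includes $\Qab$, the maximal abelian extension of $\Q$.}

\begin{theorem}\label{thm:main}
Let $K$ be an abelian extension of $\Q$, finite or infinite. Then its ring of integers $\oo_K$ has undecidable first-order theory.
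\end{theorem}

The proof in \cite{MRS26}, the only earlier one we know, has three parts.
\begin{itemize}
\item The houses of cyclotomic integers form a well-ordered set. This is a theorem of Bajpai, Das, Kedlaya and Mello \cite{BDKM}, which rests on Loxton's theorem on sums of roots of unity and on equidistribution of torsion points on tori.
\item Hence J. Robinson's criterion \cite{Rob62}, which uses Siegel's four-square theorem, applies to every ring of totally real abelian integers.
\item The general case is reduced to the totally real one by results of \cite{MRS24}, with a separate argument for imaginary quadratic fields.
\end{itemize}
We use none of these results. For the third part we give a direct argument without cases, adapted from \cite{MRS24} (see Section \ref{sec:real}). The first two parts are replaced by the following statement, whose proof is a single inequality (see Section \ref{sec:proof}).

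\begin{proposition}\label{prop:finite}
For every integer $n\ge 0$ there are positive integers $a,b,c$ such that, for every totally real algebraic integer $y$,
\[
\frac{b}{a+y^2}\ \text{ and }\ \frac{c}{1+y^2}\ \text{ are algebraic integers}
\quad\Longleftrightarrow\quad y\in\{0,\pm1,\dots,\pm n\}.
\]
\end{proposition}

Since $y$ need not be abelian here, we obtain more than Theorem \ref{thm:main}. Let $\Qtr$ be the field of all totally real algebraic numbers. The field $\Qtr(i)$ contains $\Qab$ (see Lemma \ref{lem:cm}).

\begin{theorem}\label{thm:def}
There is a first-order formula $\Gamma(x)$ without parameters that defines $\Z$ in every ring of algebraic integers $R\subset\Qtr(i)$. Every such ring has undecidable first-order theory.
\end{theorem}

Theorem \ref{thm:main} is the case $R=\oo_K$. Theorem \ref{thm:def} also contains both uniform definability statements of \cite[Proposition 1.3]{MRS26}. For $R\subset\Qtr$ it proves J. Robinson's conjecture that all totally real fields have undecidable rings of integers (see \cite[Remark 2.13]{MRS24}), of which we know no earlier proof.

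Beyond basic algebra, the only result we use without proof is the classical theorem that the first-order theory of the ring $\Z$ is undecidable (see \cite{TMR}).

\section{Background terminology}

We work in the language of rings $(0,1,+,\times)$. In formulas, $d\mid e$ abbreviates $\exists z\,(dz=e)$, and minus signs are removed by moving terms across an equation. A formula $\psi(x)$ \emph{defines} the subset $\{x\in R: R\models\psi(x)\}$ of a ring $R$.

We regard $\Qbar$ as a subfield of $\C$ and write $\bar\alpha$ for the complex conjugate of $\alpha$. A \emph{ring of algebraic integers} is any subring of $\Qbar$, containing $1$, whose elements are algebraic integers. It need not be integrally closed or stable under complex conjugation.

\begin{definition}[The house]
The \emph{house} of $\alpha\in\Qbar$ is
\[
\HH(\alpha)=\max\{|\sigma(\alpha)|:\sigma\in\Gal(\Qbar/\Q)\}.
\]
\end{definition}

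\begin{lemma}\label{lem:small}
If $\alpha$ is an algebraic integer and $\HH(\alpha)<1$, then $\alpha=0$.
\end{lemma}

\begin{proof}
The product of the conjugates of $\alpha$ is a rational integer of absolute value less than $1$.
\end{proof}

\begin{lemma}\label{lem:cm}
We have $\Qab\subset\Qtr(i)$. Every real element of $\Qtr(i)$ is totally real, and $\HH(\bar\alpha/\alpha)=1$ for every nonzero $\alpha\in\Qtr(i)$.
\end{lemma}

\begin{proof}
The real and imaginary parts of an element of $\Qab$ lie in $\Qab$. Each of them generates a real Galois extension of $\Q$, so is totally real.

Now let $\alpha=s+it$ with $s,t\in\Qtr$. If $\alpha$ is real, then $\alpha=s\in\Qtr$. In general, for each $\sigma\in\Gal(\Qbar/\Q)$ the numbers $\sigma(\alpha)=\sigma(s)\pm i\sigma(t)$ and $\sigma(\bar\alpha)=\sigma(s)\mp i\sigma(t)$ have the same absolute value.
\end{proof}

\section{Passage from arbitrary elements to totally real elements}\label{sec:real}

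We need a definable set of totally real elements that contains $\Z$. Consider the formulas
\begin{align*}
\pi(v)&:\quad \exists u\ \big[(1+3u)^2-18v^2=1\big],\\
\rho(y)&:\quad \forall m\ \big[m\ne0\ \to\ \exists q\,\exists v\ \big(v\ne0\ \land\ \pi(v)\ \land\ \pi(qv)\ \land\ m\mid (y-q)\big)\big].
\end{align*}
Thus $\rho(y)$ says that, modulo each nonzero element, $y$ is congruent to a ratio of two solutions of $\pi$.

The ideas in this section are not new. Units congruent to $1$ modulo $3$ are real, as in \cite{Sp24} and \cite[\S3]{Sp26}, and congruences with ratios built from such units force an element to be real, as in \cite[Propositions 2.3 and 2.11]{MRS24}. We take the units from a fixed Pell equation, so that it does not matter whether $R$ itself has a unit of infinite order.

\begin{proposition}\label{prop:real}
Let $R\subset\Qtr(i)$ be a ring of algebraic integers, and let $y\in R$.
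\begin{enumerate}
\item If $R\models\rho(y)$, then $y$ is totally real.
\item If $y\in\Z$, then $R\models\rho(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose first that $R\models\pi(v)$, with witness $u$. Let $\beta$ be either of the algebraic integers $u\pm v\sqrt2\in\Qtr(i)$. The two numbers $1+3(u\pm v\sqrt2)$ have product $1$, so $\e=1+3\beta$ is a unit. Therefore
\[
\frac{\beta-\bar\beta}{\e}=\frac13\Big(1-\frac{\bar\e}{\e}\Big)
\]
is an algebraic integer. Its house is at most $2/3$ by Lemma \ref{lem:cm}, so it is $0$ by Lemma \ref{lem:small}. Hence both numbers $u\pm v\sqrt2$ are real, and so is $v$.

Now suppose that $R\models\rho(y)$. Choose a rational integer $m>\HH(y-\bar y)$, and let $q,v$ be witnesses for this $m$. Then $q=(qv)/v$ is real and $z=(y-q)/m$ lies in $R$. So $(y-\bar y)/m=z-\bar z$ is an algebraic integer of house less than $1$. Thus $y=\bar y$, and $y$ is totally real by Lemma \ref{lem:cm}.

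(2) Replacing $q$ by $-q$ shows that $\rho(y)$ implies $\rho(-y)$, so we may assume $y\ge0$. Let $m\in R$ be nonzero. The ideal $mR$ contains a positive rational integer $M$, namely the absolute value of the constant term of the minimal polynomial of $m$. The ring $\Z[\sqrt2]/(3M)$ is finite, so some power $\e>1$ of the unit $3+2\sqrt2$ is congruent to $1$ modulo $3M$. Since $\e$ has norm $1$, for every $j\ge0$ we can write
\[
\e^{\pm j}=1+3u_j\pm3v_j\sqrt2\qquad\text{with } u_j,v_j\in\Z.
\]
Then $R\models\pi(v_j)$ for all $j$, and $v_1\ne0$. Moreover,
\[
q:=\frac{v_y}{v_1}=\frac{\e^{y}-\e^{-y}}{\e-\e^{-1}}=\sum_{j=0}^{y-1}\e^{\,y-1-2j}\equiv y \pmod{M\Z[\sqrt2]}.
\]
Hence $(y-q)/M\in\Z[\sqrt2]\cap\Q=\Z$. So $q\in\Z$ and $y-q\in mR$, and $q$ and $v=v_1$ are the required witnesses.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
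Put
\[
f(X)=\prod_{j=0}^{n}(X+j^2),\qquad c=f(1),\qquad a=c^{\,n+2}+1,\qquad b=f(a).
\]
If $y\in\{0,\pm1,\dots,\pm n\}$, then $a+y^2$ is one of the factors of $f(a)$ and $1+y^2$ is one of the factors of $f(1)$. So both quotients lie in $\Z$.

Conversely, let $y$ be a totally real algebraic integer for which both quotients are algebraic integers. Since $f(-y^2)\equiv f(a)=b$ modulo $(a+y^2)\Z[y]$, the number $f(-y^2)/(a+y^2)$ is an algebraic integer. Hence so is
\[
\gamma=\frac{f(-y^2)}{a+y^2}\Big(\frac{c}{1+y^2}\Big)^{n+1}
=\frac{c^{\,n+1}}{a+y^2}\,\prod_{j=0}^{n}\frac{j^2-y^2}{1+y^2}.
\]
Every conjugate $t$ of $y$ is real, so $a+t^2\ge a$ and $|j^2-t^2|\le(1+j^2)(1+t^2)$. It follows that
\begin{equation}\label{eq:key}
\HH(\gamma)\le\frac{c^{\,n+1}}{a}\prod_{j=0}^{n}(1+j^2)=\frac{c^{\,n+2}}{a}<1.
\end{equation}
By Lemma \ref{lem:small} we have $\gamma=0$. So $y^2=j^2$ for some $j\in\{0,\dots,n\}$.
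\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:def} and \ref{thm:main}]
Let $\phi_{a,b,c}(y)$ be the formula
\[
\rho(y)\ \land\ (a+y^2)\mid b\ \land\ (1+y^2)\mid c
\]
in the free variables $a,b,c,y$, and let $\Gamma(x)$ be the formula
\[
\exists a\,\exists b\,\exists c\ \Big[c\ne0\ \land\ \phi_{a,b,c}(0)\ \land\
\forall y\ \Big(\big(\phi_{a,b,c}(y)\land y^2\ne x^2\big)\to\phi_{a,b,c}(y+1)\Big)\Big].
\]
Let $R\subset\Qtr(i)$ be a ring of algebraic integers, and let $x\in R$.

Suppose that $x\in\Z$. Take $a,b,c$ from Proposition \ref{prop:finite} with $n=|x|$. By Propositions \ref{prop:finite} and \ref{prop:real}, the formula $\phi_{a,b,c}$ defines $\{-n,\dots,n\}$ in $R$. This set contains $0$, and it contains $y+1$ for each of its elements $y$ with $y^2\ne n^2$. Hence $R\models\Gamma(x)$.

Suppose that $x\notin\Z$ and yet $R\models\Gamma(x)$, with witnesses $a,b,c\in R$. No $k\in\Z$ satisfies $k^2=x^2$, so by induction $R\models\phi_{a,b,c}(k)$ for all integers $k\ge0$. In particular $c/(1+k^2)$ is an algebraic integer for every such $k$. Taking $k$ with $1+k^2>\HH(c)$, we get $c=0$ from Lemma \ref{lem:small}, a contradiction.

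So $\Gamma$ defines $\Z$ in $R$. A sentence therefore holds in $\Z$ if and only if it holds in $R$ after its quantifiers are restricted to $\Gamma$. A decision procedure for $R$ would thus give one for $\Z$, and there is none. This proves Theorem \ref{thm:def}. By Lemma \ref{lem:cm} it applies to $R=\oo_K$ for every abelian extension $K$ of $\Q$, which proves Theorem \ref{thm:main}.
\end{proof}

The shape of $\Gamma$, an induction inside a finite set cut out by divisibility conditions, is that of J. Robinson's definition of the natural numbers in the ring of integers of a number field \cite{Rob59}. Coding a finite set by the divisors of a product goes back to G\"odel \cite{God}. Combining a size bound with a congruence to force an algebraic integer into $\Z$ is familiar from the work of J. Denef and L. Lipshitz \cite{DL, Den}. The conditions used in \cite{Rob59, DL, Den} depend on the number field. The point of Proposition \ref{prop:finite} is that, for totally real $y$, the divisors $1+y^2$ and $a+y^2$ give the estimate \eqref{eq:key}, in which the degree of $y$ plays no role.

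\section{Appendix: Relation to JR-numbers}

J. Robinson's criterion \cite{Rob62} for a totally real ring $R$ uses the sets
\[
R_t=\{y\in R:\text{all conjugates of $y$ lie in }(0,t)\}.
\]
It applies when there is a least $t\in(0,\infty]$ for which $R_t$ is infinite. In the terminology of \cite{MRS26}, the ring $R$ then \emph{has a JR-number}. For work on this invariant see, for example, \cite{VV15} and \cite{GR}.

It is shown in \cite[Proposition 1.2]{MRS26} that all rings of totally real abelian integers have JR-numbers. We neither use nor reprove that statement. It does not extend to all totally real rings: M. Okazaki \cite[Theorem 1.1]{Oka} has constructed totally real fields whose rings of integers admit no such least $t$. The criterion does not apply to those rings, but Theorem \ref{thm:def} does.

\end{document}
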